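\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[arrow,matrix]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\La}{\Lambda}
\newcommand{\phz}{\varphi}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\LG}{{}^LG}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
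\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\title[The crystalline Breuil--M\'ezard conjecture for unramified groups]{Wach modules with two legs and the crystalline Breuil--M\'ezard conjecture for unramified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the geometric Breuil--M\'ezard conjecture for crystalline $L$-parameters of arbitrary regular Hodge type, for every unramified reductive group over $\Qp$ with simply connected derived group, provided that $p$ is odd and prime to the order of the Weyl group. We construct a moduli stack of Wach modules whose Frobenius may degenerate along two divisors, and compare it with a local model by means of a virtual fundamental class. We also show that the space of mod $p$ $L$-parameters has at most the expected dimension.
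\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a mod $p$ representation $\rhobar$ of the absolute Galois group of a $p$-adic field $K$. Kisin \cite{KisinPSS} constructed quotients of its lifting ring which parametrize the lifts of a given Hodge type and inertial type. These quotients are defined by flat closure, so their special fibers are hard to describe. The Breuil--M\'ezard conjecture \cite{BM}, in the geometric form given to it by Emerton and Gee \cite{EG14,EG23}, predicts that the cycles of these special fibers satisfy the linear relations which hold among the reductions of the corresponding representations of $\GL_n(\mathcal{O}_K)$. The conjecture is closely tied to automorphy lifting, and its crystalline case underlies the general form of the weight part of Serre's conjecture \cite{GHS}.

The main local tool is to resolve the deformation space by a moduli space of Breuil--Kisin modules, and to compare the resolution with a local model inside an affine Grassmannian. This method was introduced in \cite{MFFGS}, globalized by Pappas and Rapoport \cite{PR}, and extended to tame descent data by Caraiani and Levin \cite{CL}. The resulting spaces model Galois deformation rings when the Hodge type is minuscule. For other Hodge types one has to impose a monodromy condition, which has been controlled only for weights that are small with respect to $p$.

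The conjecture is known in all weights for $\GL_2(\Qp)$, through the $p$-adic local Langlands correspondence; see \cite{KisinFM,Pas} and the references in \cite[\S 8.5]{EG23}. In minimal regular weight it is known for $\GL_2$ by \cite{GK,CEGS} and for $\GL_3$ by \cite{BLL}. For small weights and generic tame types it was proved for $\GL_n$ in \cite{LLHLM}, for $\mathrm{GSp}_4$ in \cite{Lee}, and for unramified groups by Feng and Le Hung \cite{FLH}, who formulated the conjecture in that generality. For crystalline representations valued in a split group, Bartlett \cite{Bar} and Pham and Yin \cite{PY} treat weights up to roughly $(p+e-1)/e$, where $e$ is the ramification index of $K$. When $e=1$, this bound forces the Weyl module to be irreducible.

In this paper we prove the crystalline case for unramified groups, with no bound on the weights and no condition on $\rhobar$. Let $G$ be a connected reductive group over $\Z_p$, with Weyl group $W$ and dual group $H$, and let $N$ be the number of positive roots. Let $\La$ be the ring of integers of a sufficiently large finite extension of $\Qp$, with uniformizer $\varpi$ and residue field $\F$. Given an $L$-parameter $\rhobar:G_{\Qp}\to\LG(\F)$, write $R$ for its universal lifting ring over $\La$ and $R^\mu$ for the crystalline quotient of Hodge type $\mu$. For a dominant weight $\lambda$ of $G$, let $V_\lambda$ be the Weyl module over $\overline{\F}_p$, restricted to $G(\F_p)$. If $G^{\mathrm{der}}$ is simply connected, we fix a weight $\eta$ which pairs to $1$ with every simple coroot.

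\begin{thm}\label{main}
Assume that $G^{\mathrm{der}}$ is simply connected and that $p$ is odd and prime to $|W|$. There are unique cycles $Z_\sigma$ of dimension $N+\dim H$ on $\Spec R/\varpi$, indexed by the irreducible $\overline{\F}_p$-representations $\sigma$ of $G(\F_p)$, such that
\[
[\Spec R^{\lambda+\eta}/\varpi]=\sum_\sigma\,[V_\lambda:\sigma]\,Z_\sigma
\]
for every dominant weight $\lambda$.
\end{thm}

\begin{rmk}
By restriction of scalars, the theorem covers unramified groups over any unramified $K/\Qp$, including unitary and exceptional groups. The rings $R^\mu$ are versal rings of the crystalline Emerton--Gee stacks, and linear relations among cycles can be tested on versal rings. The theorem therefore gives the conjecture of \cite{FLH} for the trivial inertial type, for these primes. We do not treat nontrivial inertial types or ramified groups, and we do not show that the $Z_\sigma$ are effective.
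\end{rmk}

\begin{rmk}
The relations among the $V_\lambda$ all come from the fact that a representation and its Frobenius twist have the same restriction to $G(\F_p)$. To see this fact on the Galois side, we use Wach modules in place of Breuil--Kisin modules. The Frobenius of a Wach module degenerates along one divisor, and we allow it to degenerate along the preimage of that divisor under $\phz$ as well. We call these two divisors the \emph{legs}. In characteristic $0$, a modification of type $\nu$ at the second leg can be moved to the first leg without changing the Galois representation. Modulo $p$, the second leg is $p$ times the first, and the same modification has type $p\nu$. Comparing the two gives the required relation.

Moving a leg in this way imitates the partial Frobenius maps of Drinfeld and V.~Lafforgue \cite{Laf}. Our local model is a $\Gamma$-twisted relative of the variety of triples in \cite{BFM}, and a related symmetry of mod $p$ Breuil--Kisin modules is used in \cite{BGK}. The idea of degenerating flag varieties to obtain Breuil--M\'ezard identities appears in \cite{Bar}. The idea of proving such identities by equivariant localization comes from \cite{FLH}, and is also used in \cite{PY}.
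\end{rmk}

In contrast with \cite{CL}, the map from our moduli space to its local model is not smooth, and we pull back cycles by a Gysin map. This gives identities only up to rational equivalence. The following bound turns them into identities of cycles.

\begin{thm}\label{count}
Assume that $p$ is odd and prime to $|W|$. As $q$ runs over the powers of $p$, the number of $L$-parameters $G_{\Qp}\to\LG(\F_q)$ is $O(q^{N+\dim H})$.
\end{thm}

In other words, the reduced Emerton--Gee stack of $G$ has dimension at most $N$. For $\GL_n$ this is due to Emerton and Gee \cite{EG23}, and for classical groups to Lin \cite{Lin}; it is listed in \cite{FLH} as open in types $E$ and $F$. The condition $p\nmid|W|$ enters the proof of Theorem~\ref{main} only through this bound.

Theorem~\ref{main} has the following consequence for the existence of lifts.

\begin{cor}\label{lifts}
Under the hypotheses of Theorem~\ref{main}, suppose that $\rhobar$ has a crystalline lift of Hodge type $\lambda_0+\eta$ for some dominant $\lambda_0$.
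\begin{enumerate}
\item It has a crystalline lift of Hodge type $\lambda+\eta$ for some $p$-restricted $\lambda$.
\item Let $\lambda$ run over the dominant weights which agree with $\lambda_0$ on the $\F_p$-points of the center of $G$. As the distance from $\lambda$ to the walls tends to infinity, the Hilbert--Samuel multiplicity of $R^{\lambda+\eta}/\varpi$ is asymptotic to $c\cdot\dim V_\lambda$, for a constant $c>0$. In particular, $\rhobar$ has a crystalline lift of Hodge type $\lambda+\eta$ for every such $\lambda$ far enough from the walls.
\end{enumerate}
\end{cor}

\subsection{Overview of the paper}
In Section~\ref{sec:models} we define the local model and prove an identity of cycles on its special fiber. In Section~\ref{sec:wach} we introduce Wach modules with two legs, attach virtual classes on their moduli stack to cycles on the local model, and compute these classes in characteristic $0$. Section~\ref{sec:count} proves Theorem~\ref{count} and is independent of the two sections before it. In Section~\ref{sec:galois} we transfer the virtual classes to deformation rings and prove Theorem~\ref{main} and Corollary~\ref{lifts}.

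\subsection{Notation}
The prime $p$ is odd throughout, and $F=\La[1/p]$. The dual group $H$ is a pinned split group over $\Z$, with maximal torus $T$. We identify $X=X_*(T)$ with the weight lattice of $G$. The letter $\alpha$ always denotes a root of $H$. Let $\theta$ be the pinned automorphism of $H$ given by arithmetic Frobenius, so that $\LG=H\rtimes\langle\theta\rangle$. Then $\langle\theta\rangle=\Gal(K_G/\Qp)$, where $K_G$ is the splitting field of $G$, and we fix an embedding $K_G\hookrightarrow F$. An \emph{$L$-parameter} over $S$ is a continuous homomorphism $G_{\Qp}\to H(S)\rtimes\langle\theta\rangle$ which lifts the natural map to $\langle\theta\rangle$. We fix a closed embedding $\LG\subset\GL_n$ over $\La$.

For $\mu\in X$ strictly dominant and $\nu\in X$ dominant, set
\[
a_\mu=\sum_{w\in W}\sgn(w)e^{w\mu},\qquad m_\nu=\sum_{\nu'\in W\nu}e^{\nu'} .
\]
These form bases of the alternating part $\Z[X]^{\sgn}$ and of the invariant part $\Z[X]^W$ of $\Z[X]$.

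The Hodge type of a crystalline $L$-parameter is the Hodge type of its restriction to $G_{K_G}$ at a chosen embedding of $K_G$; it is a dominant element of $X$. Changing the embedding or the sign convention replaces $\mu$ by $\theta^i\mu$ or $-w_0\theta^i\mu$. This does not affect Theorem~\ref{main}, as is clear from its equivalent form, Theorem~\ref{relation}. We use the normalization of Proposition~\ref{berger}. The ring $R^\mu$ is the reduced $\La$-flat quotient of $R$ whose $\overline{\Q}_p$-points are the crystalline lifts of type $\mu$; see \cite{KisinPSS,BG}.

Chow groups are graded by dimension, and a flat $\La$-scheme has dimension one more than its fibers. We use refined Gysin maps and specialization as in \cite[Chapters 6 and 20]{Ful}, their equivariant versions over fields and over $\La$ as in \cite{EdG1}, and the chapter on Chow homology in \cite{stacks} for schemes of finite type over $R$.

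\section{Local models}\label{sec:models}

In this section we define a scheme $\cM$ over $\La$ which parametrizes a semilinear automorphism of the trivial $H$-torsor on a disc, together with a modification that is stable under it. We then compute the specializations of certain components of its generic fiber.

Give $\La[\![\pi]\!]$ the operators $\phz(\pi)=(1+\pi)^p-1$ and $a(\pi)=(1+\pi)^a-1$ for $a\in\Z_p^\times$. The ring of invariants of $\mu_{p-1}\subset\Z_p^\times$ is $\La[\![u]\!]$, where $u=\prod_{a\in\mu_{p-1}}a(\pi)$. It carries commuting actions of $\phz$ and of the generator $\gamma=1+p$ of $\Gamma=1+p\Z_p$. The element $E_1=u-p$ generates the same ideal of $\La[\![\pi]\!]$ as $\phz(\pi)/\pi$. Let $E_2$ be the distinguished polynomial of degree $p$ which generates $(\phz(E_1))$, and set $Q=E_1E_2$. Modulo $\varpi$ we have $E_1=u$ and $E_2=u^p$. The ideals $(u)$, $(E_1)$, $(E_2)$ are stable under $\gamma$, and
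\begin{equation}\label{basic}
(\phz(u))=(uE_1^{p-1}),\qquad \gamma\equiv\mathrm{id}\bmod uE_1,\qquad \gamma(E_i)/E_i\equiv1\bmod u .
\end{equation}
The congruences hold because $\gamma$ fixes the points $\pi=0$ and $\pi=\zeta_p-1$.

For any $\La$-algebra $S$, let $\fA_S=\varprojlim_i S[u]/(uQ)^i$. The operators $\phz$ and $\gamma$ act $S$-linearly on $\fA_S$. If $p$ is nilpotent in $S$, then $\fA_S=S[\![u]\!]$ and $\fA_S[1/Q]=S(\!(u)\!)$. Set
\[
L^+H(S)=H(\fA_S),\qquad LH(S)=H(\fA_S[1/Q]).
\]
On points of $H$, \emph{the symbol $\phz$ always denotes the composite of the ring map $\phz$ with $\theta^{-1}$}. If $f$ is a monomial in $u,E_1,E_2$, let $\cK(f)\subset L^+H$ be the kernel of reduction modulo $f$. The quotient $H_f=L^+H/\cK(f)$ is a smooth affine group scheme with connected fibers.

The quotient $\Gr=LH/L^+H$ is the Beilinson--Drinfeld Grassmannian of the divisor $Q=0$, as in \cite{Lev} and \cite[\S2]{CL}. It is ind-projective over $\La$. For $h\geq0$, let $LH^{\leq h}$ be defined by $g,g^{-1}\in Q^{-h}M_n(\fA_S)$, and let $\Gr^{\leq h}$ be its image, a projective $\La$-scheme. We always take $h$ so large that $E_1^\mu$ and $E_2^\mu$ lie in $LH^{\leq h}$ for the finitely many $\mu\in X$ under discussion. Put
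\[
J=u^{4h+3}E_1^{2h+2}E_2,\qquad J'=JQ^{2h}.
\]
These are chosen so that
\begin{equation}\label{deep}
\phz(J)\in(J'Q),\qquad g^{-1}\cK(J')g\subset\cK(J)\quad\text{for }g\in LH^{\leq h}.
\end{equation}
Let $\cB=\cK(uE_1)/\cK(J')$. This is a smooth group scheme over $\La$; let $b$ be its relative dimension.

\begin{defn}
The \emph{local model} is the closed subscheme
\[
\cM=\{(gL^+H,B')\in\Gr^{\leq h}\times\cB\mid g^{-1}B'\gamma(g)\in\cK(u)\}.
\]
The group $H_{J'}$ acts on $\cM$ by the \emph{gauge action} $k\cdot(x,B')=(kx,kB'\gamma(k)^{-1})$.
\end{defn}

Both the condition and the action are well defined by \eqref{basic} and \eqref{deep}. In particular, the constant torus $T$ acts on $\cM$. By \eqref{basic}, $\cM$ contains the flat $T$-fixed subschemes $\{E_1^{\lambda}E_2^{\nu}\}\times\cB^T$ for all $\lambda,\nu\in X$ within the bound $h$. Both fibers of $\cB^T$ are open subsets of affine spaces.

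We will use the localization theorem in the following form. Write $A^T_*(-)_{\loc}$ for equivariant Chow groups tensored with the fraction field of $\mathrm{Sym}\,X^*(T)$.

\begin{lemma}\label{localization}
Let $Z$ be a $T$-scheme of finite type over a field, whose reduced fixed locus is a disjoint union of nonempty open subsets $Z_i$ of affine spaces. Then the $[Z_i]$ form a basis of $A_*^T(Z)_{\loc}$. Let $C\subset Z$ be a $T$-stable closed subvariety. The coefficient of $[Z_i]$ in $[C]$ is zero if $Z_i\not\subset C$. If $Z_i\subset C$ and $C$ is smooth at the generic point of $Z_i$, the coefficient is the inverse of the product of the weights of the normal bundle of $Z_i$ in $C$.
\end{lemma}
\begin{proof}
The first statement is \cite[Theorem 1]{EdG2}, since the Chow group of $Z_i$ is freely generated by $[Z_i]$. The same is true for any dense open subset of $Z_i$. The coefficient can therefore be computed on any $T$-stable open set which meets $Z_i$, where it is given by the self-intersection formula.
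\end{proof}

\subsection{Special fiber}

For dominant $\lambda$, let $\cM^\lambda\subset\cM_\F$ be the reduced preimage of the Schubert cell of $u^\lambda$.

\begin{prop}\label{special}
The scheme $\cM_\F$ has dimension at most $b+N$. The map from its group of $(b+N)$-dimensional cycles to $A_*^T(\cM_\F)_{\loc}$ is injective.
\end{prop}
\begin{proof}
The gauge action is transitive on the Schubert cell, which has dimension $\sum_{\alpha>0}\langle\alpha,\lambda\rangle$. Since $u^{-\lambda}\gamma(u^\lambda)\in\cK(u)$, the fiber of $\cM^\lambda$ over $u^\lambda$ is the image in $\cB_\F$ of
\[
\cK(u^2)\cap u^\lambda\cK(u)u^{-\lambda}.
\]
The root group decomposition shows that this is an affine space of codimension $\sum_{\alpha>0}\max(0,\langle\alpha,\lambda\rangle-1)$. Hence $\cM^\lambda$ is smooth and irreducible, of dimension
\[
b+\#\{\alpha>0\mid\langle\alpha,\lambda\rangle\neq0\}.
\]
The $(b+N)$-dimensional subvarieties of $\cM_\F$ are thus the closures $C_\lambda$ of the $\cM^\lambda$ with $\lambda$ strictly dominant.

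The components of the fixed locus are the $\{u^\mu\}\times\cB^T_\F$. By Lemma~\ref{localization}, the component indexed by a dominant $\mu$ occurs in $[C_\lambda]$ only if $\mu\leq\lambda$, and it does occur for $\mu=\lambda$. The classes $[C_\lambda]$ are therefore linearly independent.
\end{proof}

\subsection{Generic fiber}

If $S$ is an $F$-algebra, then $\fA_S=\fA_{S,0}\times\fA_{S,1}\times\fA_{S,2}$ is the product of the completions along $u$, $E_1$ and $E_2$. We use the subscripts $0,1,2$ for the corresponding factors of all our objects. The Frobenius has the form
\begin{equation}\label{triangular}
\phz(y_0,y_1,y_2)=(\phz(y_0),\phz(y_0),\phz(y_1)).
\end{equation}
Using the local parameter $\log(1+\pi)$ and taking invariants under $\mu_{p-1}$, we obtain the following description. The rings $\fA_{S,0}$ and $\fA_{S,1}$ are power series rings over $S$ in one variable, on which $\gamma$ acts by $(1+p)^{p-1}$ and by $1+p$ respectively. The map $\phz$ induces a $\gamma$-equivariant isomorphism $K_1\otimes_{\Qp}\fA_{S,1}\cong\fA_{S,2}$, where $K_1\subset\Qp(\zeta_{p^2})$ has degree $p$ and $\gamma$ generates $\Gal(K_1/\Qp)$.

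It follows that the fixed locus of $\gamma$ on $\Gr_1$ is the fixed locus of loop rotation, namely
\[
\Fl=\coprod_{\mu\text{ dominant}}\Fl_\mu,\qquad \Fl_\mu=H\cdot E_1^\mu .
\]
Each $\Fl_\mu$ is a partial flag variety, and it has dimension $N$ exactly when $\mu$ is strictly dominant. The element $\gamma$ generates a dense subgroup of $\Gal(K_1/\Qp)\times\mathbb{G}_m$, which acts on $\Gr_2\cong\Res_{K_1/\Qp}\Gr_1$. Therefore
\begin{equation}\label{descent}
\phz:\Fl=\Gr_1^\gamma\xrightarrow{\ \sim\ }\Gr_2^\gamma .
\end{equation}

We have $\cM_F=\cB_0\times\cM_1\times\cM_2$, where $\cM_i\subset\Gr_i^{\leq h}\times\cB_i$ is defined by $B'\gamma(x)=x$. Here $\cB_1$ consists of elements congruent to $1$ modulo $E_1$, whereas $\cB_2=H_{J',2}$. For $\lambda$ strictly dominant and $\nu$ dominant, let $M_\lambda\subset\cM_1$ be the closure of the locus where $x$ lies in the orbit of $E_1^\lambda$. Let $S_\nu\subset\cM_2$ be the closure of the locus where $x$ lies in the orbit of $E_2^\nu$.

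Let $e_i$ be the product of the nonzero weights of $T$ on $\Lie\cB_i$. It is a power of the product of all the roots, so it is invariant under $\theta$. Let $\Pi$ be the product of the positive roots.

\begin{lemma}\label{generic}
The varieties $M_\lambda$ and $S_\nu$ have dimensions $\dim\cB_1+N$ and $\dim\cB_2$.
\begin{enumerate}
\item The fixed components contained in $M_\lambda$ are the $\{E_1^{w\lambda}\}\times\cB_1^T$ for $w\in W$. The variety $M_\lambda$ is smooth along them, and the normal weights have product $\sgn(w)\Pi e_1$.
\item The fixed components contained in $S_\nu$ are the $\{E_2^{\nu'}\}\times\cB_2^T$ for $\nu'\in W\nu$. The variety $S_\nu$ is smooth at their generic points, and the normal weights have product $e_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The element $\gamma$ acts on each graded piece of the congruence filtration of $\cB_1$ by a scalar different from $1$. Hence $k\mapsto k\gamma(k)^{-1}$ is an automorphism of the scheme $\cB_1$. The map $(k,x)\mapsto(kx,k\gamma(k)^{-1})$ is then a $T$-equivariant isomorphism from $\cB_1\times(\Fl\cap\Gr_1^{\leq h})$ to $\cM_1$. It identifies $M_\lambda$ with $\cB_1\times\Fl_\lambda$, and the claims follow.

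(2) Over $\overline{F}$, the space $\Gr_2$ is a product of $p$ affine Grassmannians, which $\gamma$ permutes cyclically. A point of $\cM_2$ thus has the same Schubert type in every factor. Likewise, the fixed components of $\cM_2$ are the $\{E_2^{\nu'}\}\times\cB_2^T$. The fiber of $\cM_2$ over $E_2^\nu$ is the stabilizer of $E_2^\nu$ in $\cB_2$, which is connected. So the stratum of $\cM_2$ over each orbit is smooth and irreducible of dimension $\dim\cB_2$.

Choose $t\in T(F)$ such that no $\alpha(t)$ is a $p$-adic unit, and consider the point $(E_2^{\nu'},t)$. The tangent space there to the fiber of $\cM_2\to\cB_2$ consists of vectors fixed by $\Ad(t)\gamma$ in the tangent space of $\Gr_2$. The eigenvalues of $(\Ad(t)\gamma)^p$ on the latter have the form $\alpha(t)^p(1+p)^{pi}$, or $(1+p)^{pi}$ with $i<0$. None of these is $1$, so $\cM_2\to\cB_2$ is unramified at this point. Since the stratum through the point has dimension $\dim\cB_2$, the map is \'etale there and the stratum is a neighborhood of the point. This proves (2).
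\end{proof}

\begin{defn}
Let $M(\lambda,\nu)\subset\cM$ be the Zariski closure of $\cB_0\times M_\lambda\times S_\nu$. It is stable under the gauge action and flat over $\La$ of relative dimension $b+N$.
\end{defn}

\begin{thm}\label{modelidentity}
Write $a_\lambda m_{p\nu}=\sum_\mu n_\mu a_\mu$. Then
\[
[M(\lambda,\nu)_\F]=\sum_\mu n_\mu[M(\mu,0)_\F]
\]
as cycles on $\cM_\F$.
\end{thm}
\begin{proof}
By Lemmas~\ref{localization} and \ref{generic}, in $A_*^T(\cM_F)_{\loc}$ we have
\[
\Pi e_0e_1e_2\,[M(\lambda,\nu)_F]=\sum_{w\in W}\sum_{\nu'\in W\nu}\sgn(w)\,[\{E_1^{w\lambda}E_2^{\nu'}\}\times\cB^T_F].
\]
Specialization is linear over $\mathrm{Sym}\,X^*(T)$, and the term indexed by $(w,\nu')$ specializes to $[\{u^{w\lambda+p\nu'}\}\times\cB^T_\F]$. If we denote $[\{u^\mu\}\times\cB_\F^T]$ by $e^\mu$, this gives
\[
\Pi e_0e_1e_2\,[M(\lambda,\nu)_\F]=a_\lambda m_{p\nu}.
\]
The same formula applies to each $M(\mu,0)$. The two sides of the theorem therefore agree in $A_*^T(\cM_\F)_{\loc}$, and we conclude by Proposition~\ref{special}.
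\end{proof}

\section{Wach modules with two legs}\label{sec:wach}

In this section we construct a stack $Y$ of finite type over $\La$ whose $p$-adic completion classifies Wach modules. We then use $\cM$ to define classes in its Chow group. For an $H$-torsor $\cN$ over $\fA_S$, we write $\phz^*\cN$ for its pullback along $\phz$, pushed out along $\theta^{-1}$.

\begin{defn}
Let $S$ be a $\La$-algebra. A \emph{Wach module} of height $\leq h$ over $S$ is an $H$-torsor $\cN$ over $\fA_S$ with isomorphisms $\phz^*\cN[1/Q]\cong\cN[1/Q]$ and $\gamma^*\cN\cong\cN$. We require that, \'etale locally on $S$, they are given by $A\in LH^{\leq h}$ and $B\in\cK(u)$ satisfying
\[
A\phz(B)=B\gamma(A).
\]
We say that $\cN$ has \emph{one leg} if $A\in H(\fA_S[1/E_1])$.
\end{defn}

A change of trivialization replaces $(A,B)$ by $(kA\phz(k)^{-1},kB\gamma(k)^{-1})$, with $k\in L^+H$.

Let $\widetilde{\cM}\to\cM$ be the $H_J$-torsor obtained by remembering $g$ modulo right multiplication by $\cK(J)$. By \eqref{deep}, the element $B=g^{-1}B'\gamma(g)$ is well defined modulo $\cK(J)$, and $\phz(B)$ is well defined modulo $\cK(J')$. By \eqref{basic}, $\phz(B)$ lies in $\cK(uE_1)$. We obtain a morphism
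\[
\delta:\widetilde{\cM}\to\cB,\qquad \delta(g,B')=B'^{-1}\phz(B).
\]
Let $H_J$ act on $\widetilde{\cM}$ by
\begin{equation}\label{action}
k\cdot(g,B')=\bigl(\phz(k)gk^{-1},\ \phz(k)B'\gamma\phz(k)^{-1}\bigr),
\end{equation}
and on $\cB$ by conjugation through $\gamma\phz(k)$. Then $\delta$ is equivariant.

\begin{defn}
Set $\widetilde{Y}=\delta^{-1}(1)$ and $Y=[\widetilde{Y}/H_J]$.
\end{defn}

We have a diagram
\[
\xymatrix{&\widetilde{Y}\ar[dl]\ar[dr]&\\ Y&&\cM}
\]
in which the left arrow is a torsor. The right arrow is the restriction of a torsor to the zero locus of $\delta$. Putting $A=g^{-1}$ identifies $\widetilde{Y}$ with the scheme of pairs $(A,B)\in(\cK(J)\backslash LH^{\leq h})\times(\cK(u)/\cK(J))$ such that $B\equiv A\phz(B)\gamma(A)^{-1}$ modulo $\cK(J)$. Thus every Wach module over $S$ has a truncation in $Y(S)$. The next result is a variant of \cite[Proposition 2.2]{PR}.

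\begin{prop}\label{straighten}
If $p$ is nilpotent in $S$, truncation is an equivalence from the groupoid of Wach modules of height $\leq h$ over $S$ to $Y(S)$.
\end{prop}
\begin{proof}
We may work \'etale locally on $S$. Let $\mathfrak{a}=(\varpi,u)$. If $k\equiv1\bmod J\mathfrak{a}^i$ and $A\in LH^{\leq h}$, then $A\phz(k)A^{-1}\equiv1\bmod J\mathfrak{a}^{i+1}$ by \eqref{deep}.

Given a point $(A,B)$ of $\widetilde{Y}$, lift $A$ arbitrarily. The map $B\mapsto A\phz(B)\gamma(A)^{-1}$ is a contraction of the coset $\cK(J)B$. So there is a unique lift of $B$ for which $(A,B)$ is a Wach module. If $A'\in\cK(J)A$ is another lift, then $k\mapsto A'\phz(k)A^{-1}$ is a contraction of $\cK(J)$. So $A'=kA\phz(k)^{-1}$ for a unique $k\in\cK(J)$. By uniqueness, this $k$ also matches the two lifts of $B$. Hence $\cK(J)$ acts simply transitively on the trivialized Wach modules with a given truncation.
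\end{proof}

The unit section of $\cB$ is a regular embedding of codimension $b$. It gives an equivariant refined Gysin map $\delta^!$ from $\widetilde{\cM}$ to $\widetilde{Y}$.

\begin{defn}
Let $C$ be a cycle of dimension $b+j$ on $\cM$ whose components are stable under the gauge action. Its pullback $\widetilde{C}$ to $\widetilde{\cM}$ is stable under \eqref{action}, and we set
\[
[C]^{\vir}=\delta^![\widetilde{C}]\in A_j(Y).
\]
The same formula attaches a class on $Y_\F$ to a gauge-stable cycle on $\cM_\F$.
\end{defn}

Since Gysin maps commute \cite[Theorem 6.4]{Ful}, the intersection of $[M(\lambda,\nu)]^{\vir}$ with the divisor $\varpi=0$ is $[M(\lambda,\nu)_\F]^{\vir}$.

\subsection{Generic fiber}\label{ssec:generic}

By \eqref{triangular}, over $F$ the map $\delta$ has components
\[
\delta_0=B_0'^{-1}\phz(B_0),\qquad\delta_1=B_1'^{-1}\phz(B_0),\qquad\delta_2=B_2'^{-1}\phz(B_1).
\]
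We solve these equations in turn. Write $H_{J,0}=\cB_0\rtimes H$. As in Lemma~\ref{generic}(1), there is a unique element of $\cB_0$ whose action \eqref{action} makes $B_0=1$. The equation $\delta_0=1$ then says that $g_0$ is fixed by $\gamma$, that is, $g_0\in H$. So the locus $\delta_0=1$ in $\widetilde{\cM}_0=H_{J,0}\times\cB_0$ is isomorphic to $\cB_0\times H$. In particular, it is smooth of the expected codimension $\dim\cB_0$.

Once $B_0=1$, the remaining equations descend to the twisted product
\[
\cA=(\widetilde{\cM}_1\times\widetilde{\cM}_2)/(H_{J,1}\times H_{J,2}),
\]
which is a bundle over $\cM_1$ with fiber $\cM_2$. There $\delta'=(B_1'^{-1},B_2'^{-1}\phz(B_1))$ is an $H$-equivariant section of a twisted form of $\cB_1\times\cB_2$. Let $\cC\subset\cA$ be the locus $\delta'=1$. On this locus $B_1'=1$ and $B_2'=\phz(g_1^{-1}\gamma(g_1))$. The conditions defining $\cM_1$ and $\cM_2$ then say that $g_1L^+H$ and $\phz(g_1)g_2L^+H$ are fixed by $\gamma$. Using \eqref{descent}, define $x_1,x_2\in\Fl$ by
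\begin{equation}\label{x1x2}
x_1=g_1L^+H,\qquad\phz(x_2)=\phz(g_1)g_2L^+H .
\end{equation}
This identifies $\cC$ with the closed subscheme of $\Fl\times\Fl$ on which both $x_1$ and the position of $x_2$ relative to $x_1$ are bounded by $h$. We have shown that $Y_F\cong[(H\times\cC)/H]$. After reparametrizing the acting group by $\theta$, its action on $\cC$ is the diagonal one. In particular, there is a smooth morphism
\[
\kappa:Y_F\to[\cC/H].
\]

\begin{rmk}\label{meaning}
Let $\cN=(\cN_0,\cN_1,\cN_2)$ be a Wach module over an $F$-algebra. Then $\cN_0$ is the base change of its torsor of $\gamma$-invariants. The Frobenius identifies $\cN_1$ and $\cN_2$ with $\gamma$-stable lattices in $\phz^*\cN_0[1/E_1]$ and in $\phz^*\phz^*\cN_0[1/E_2]$. These lattices are $x_1$ and $\phz(x_2)$. Thus $\cN$ has one leg if and only if $x_1=x_2$. A $\gamma$-stable modification of $\cN$ along $E_1$ replaces $x_1$ by an arbitrary point of $\Fl$, and leaves $\cN_0$ and $x_2$ unchanged.
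\end{rmk}

Let $M_\lambda\widetilde{\times}S_\nu\subset\cA$ be the bundle over $M_\lambda$ with fiber $S_\nu$, and let $\cC'$ be its intersection with $\cC$. On $\cC'$ we have $x_1\in\Fl_\lambda$, and the position of $x_2$ relative to $x_1$ is at most $\theta\nu$. So $x_2$ defines a proper map from $\cC'$ to $\Fl'=\coprod_{\mu\leq\lambda+\theta\nu}\Fl_\mu$. Set
\[
c_{\lambda,\nu}=\delta'^{\,!}[M_\lambda\widetilde{\times}S_\nu]\in A_N^H(\cC').
\]

\begin{prop}\label{genericclass}
The restriction of $[M(\lambda,\nu)]^{\vir}$ to $Y_F$ is $\kappa^*c_{\lambda,\nu}$. If $a_\lambda m_{\theta\nu}=\sum_\mu n'_\mu a_\mu$, then
\[
(x_2)_*c_{\lambda,\nu}=\sum_\mu n'_\mu[\Fl_\mu]\quad\text{in }A_N^H(\Fl').
\]
\end{prop}
\begin{proof}
By \cite[Theorem 6.5]{Ful}, we may apply first $\delta_0^!$ and then $(\delta_1,\delta_2)^!$. The first step gives the fundamental class of the locus $\delta_0=1$, since that locus in $\widetilde{\cM}_0$ is smooth of the expected codimension. Dividing by the free action of $\cB_0\times H_{J,1}\times H_{J,2}$ leaves the class of $H\times(M_\lambda\widetilde{\times}S_\nu)$, to which we apply $\delta'^{\,!}$. This proves the first statement.

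Over the fixed component $\{E_1^{\lambda'}\}\times\cB_1^T$ of $\cM_1$, the choice $g_1=E_1^{\lambda'}$ trivializes the bundle $\cA$, and $T$ acts on the fiber $\cM_2$ through $\theta^{-1}$. The fixed components of $\cA$ are therefore
\[
Z_{\lambda',\nu'}=\{(E_1^{\lambda'},E_2^{\nu'})\}\times\cB_1^T\times\cB_2^T .
\]
Lemmas~\ref{localization} and \ref{generic} give
\[
\Pi e_1e_2\,[M_\lambda\widetilde{\times}S_\nu]=\sum_{w\in W}\sum_{\nu'\in W\nu}\sgn(w)[Z_{w\lambda,\nu'}].
\]
The section $\delta'$ maps $Z_{\lambda',\nu'}$ isomorphically onto $\cB_1^T\times\cB_2^T$. By the excess intersection formula, $\delta'^{\,!}[Z_{\lambda',\nu'}]$ is $e_1e_2$ times the class of a point. At that point $\phz(g_1)g_2L^+H=E_2^{\theta^{-1}\lambda'+\nu'}L^+H$, so $x_2=E_1^{\lambda'+\theta\nu'}$ by \eqref{x1x2}.

Denote the class of the point $E_1^\mu$ in $A^T_*(\Fl)_{\loc}$ by $e^\mu$. We have shown that $\Pi\cdot(x_2)_*c_{\lambda,\nu}=a_\lambda m_{\theta\nu}$. On the other hand, $A_N^H(\Fl')$ is freely generated by the $[\Fl_\mu]$ with $\mu$ strictly dominant, and $\Pi\cdot[\Fl_\mu]=a_\mu$. The second statement follows.
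\end{proof}

\section{Counting mod $p$ parameters}\label{sec:count}

In this section we prove Theorem~\ref{count}, so we assume that $p\nmid|W|$. The implied constants do not depend on $q$. We sort the parameters according to Kempf's optimal cocharacter, in the manner of the stratification of the null cone by Kirwan \cite{Kir} and Ness \cite{Ness}.

We begin with two reductions. Let $Z(H)$ be the center of $H$. The nonempty fibers of the map from parameters for $H$ to parameters for $H^{\mathrm{ad}}$ are torsors under $Z^1(G_{\Qp},Z(H)(\F_q))$. The coefficient group has order prime to $p$. By the local Euler characteristic formula, the number of these cocycles is $|Z(H)(\F_q)|\cdot|H^2|$. By local duality, $|H^2|$ is at most the number of homomorphisms from $Z(H)(\F_q)$ to the roots of unity in $K_G$, which is bounded. So we may assume that $H$ is adjoint.

The group $H$ is then a product of groups induced from simple ones. By Shapiro's lemma, induction preserves the groupoid of parameters, and hence the number of parameters divided by $|H(\F_q)|$. We may therefore change notation for the rest of the section as follows. The group $H$ is simple and adjoint over $\F_p$, and the parameters are defined on $G_K$, where $K/\Qp$ is unramified of degree $m$. The order of $\theta$ divides $|W|$. We must show that there are $O(q^{mN+\dim H})$ parameters.

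The prime $p$ is very good for $H$. So $\fh=\Lie H$ has a nondegenerate $\LG$-invariant symmetric form. Moreover, for any subalgebra of $\fh$, its centralizer in $\fh$ is the Lie algebra of its reduced centralizer in $H$ \cite[Theorem 1.2]{BMRT}.

Fix a rational inner product on $X_\Q$ which is invariant under $W\rtimes\langle\theta\rangle$. A rational cocharacter $x$ of $H_{\overline{\F}_p}$ defines a parabolic subgroup $P_x=L_xU_x$ and a grading $\fh=\bigoplus_r\fh_r$. For an interval $I$ we write $\fh_I=\bigoplus_{r\in I}\fh_r$. Let $H_{x,\geq1}$ be the subgroup generated by the root groups with $\langle\alpha,x\rangle\geq1$.

\begin{defn}
Let $P\subset H(\F_q)$ be a $p$-subgroup. We say that $x$ is \emph{optimal} for $P$ if it has minimal norm among the rational cocharacters with $P\subset H_{x,\geq1}$.
\end{defn}

We apply Kempf's theorem \cite[Theorems 3.4 and 4.2]{Kempf} to the tuple of elements of $P$ and the closed orbit $\{1\}$. It says that optimal cocharacters exist, that they all have the same parabolic $P_x$, that they form a torsor under $U_x$, and that one of them is defined over $\F_q$. The normalizer of $P$ in $\LG$ permutes them. The same statements hold for a finite subset of $\fh$ which lies in some $\fh_{\geq1}$, with $\fh_{\geq 1}$ in place of $H_{x,\geq1}$.

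If $x$ is optimal for $P$ and $g\in P$, let $v_g\in\fh_1$ be the image of $g$ in $H_{x,\geq1}/H_{x,>1}\cong\fh_1$.

\begin{lemma}\label{kempf}
If $\xi\in\fh_r$ with $r<0$, and $[v_g,\xi]=0$ for all $g\in P$, then $\xi=0$.
\end{lemma}
\begin{proof}
We claim that $x$ is optimal for the set $\{v_g\}$. The image of $x$ rescales the $v_g$. It therefore normalizes their optimal parabolic, and so lies in it. Hence some $x'$ which is optimal for $\{v_g\}$ lies in a common maximal torus with $x$. Write each $g\in P$ as a product of root elements for that torus. Every root $\alpha$ which occurs satisfies either $\langle\alpha,x\rangle>1$, or both $\langle\alpha,x\rangle=1$ and $\langle\alpha,x'\rangle\geq1$. So $P\subset H_{y,\geq1}$ for $y=(1-\epsilon)x+\epsilon x'$ and small rational $\epsilon>0$. This forces $|x'|\geq|x|$, and proves the claim.

The centralizer of $\{v_g\}$ in $H$ is thus contained in $P_x$. Its Lie algebra is the centralizer of $\{v_g\}$ in $\fh$, which is therefore contained in $\fh_{\geq0}$.
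\end{proof}

\begin{lemma}\label{normalform}
The image of any parameter over $\F_q$ has a normal Sylow $p$-subgroup $P$. After conjugation by $H(\F_q)$, the parameter has the form $\rho=c\rho_0$, where for some $x$ in a fixed finite subset of $X_\Q$:
\begin{enumerate}
\item $\rho_0$ is a parameter whose image has order prime to $p$ and centralizes $x$;
\item $c$ is a cocycle with values in $H_{x,\geq1}(\F_q)$, for the action through $\rho_0$;
\item $x$ is optimal for $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Sigma$ be the image, and let $y$ be optimal for the image of wild inertia. Then $\Sigma$ normalizes $P_y$. The quotient $N_{\LG}(P_y)/U_y$ is identified with the normalizer of the pair $(P_y,L_y)$. The image of $\Sigma$ in it is generated by an element $s\in L_y$ of order prime to $p$ and an element $f$ with $fsf^{-1}=s^{p^m}$. Some element of $fZ_{L_y}(s)^\circ$ normalizes a given maximal torus containing $s$. So $f$ acts on $\langle s\rangle$ through an element of $W\rtimes\langle\theta\rangle$, which has order prime to $p$. The $p$-part of $f$ therefore centralizes $s$, and generates a normal Sylow subgroup of $\langle s,f\rangle$. As $\Sigma\cap U_y$ is a $p$-group, $\Sigma$ has a normal Sylow $p$-subgroup $P$.

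By the Schur--Zassenhaus theorem, $\Sigma=P\rtimes\Sigma_0$. The $\F_q$-rational optimal cocharacters for $P$ form a torsor under a $p$-group, compatibly with the action of $\Sigma_0$. So $\Sigma_0$ fixes one of them, say $x$. We conjugate $x$ into $X_\Q$, and take $\rho_0$ to be the projection of $\rho$ to $\Sigma_0$. Finally, $x$ is the point of least norm in a polyhedron defined by inequalities $\alpha\geq1$ for some set of roots. This leaves finitely many possibilities.
\end{proof}

Fix $x$ from now on, and write $L=L_x$, $U=H_{x,\geq1}$ and $\fu=\fh_{\geq1}$. Let $\omega$ be the mod $p$ cyclotomic character. For $\rho_0$ as in (1), set
\[
V=\{v\in\fh_{[1,2)}\mid\rho_0(g)v=\omega(g)v\text{ for all }g\in G_K\}.
\]

\begin{lemma}\label{cocycles}
Uniformly in $\rho_0$, the number of cocycles $c$ which satisfy {\rm(2)} and {\rm(3)} is $O(q^{(m+1)\dim\fu+\dim V})$.
\end{lemma}
\begin{proof}
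Let $c$ be such a cocycle, and let $G_K$ act on $\fu$ through $\rho=c\rho_0$. The dual of $H^2(G_K,\fu)$ is the $\omega^{-1}$-eigenspace in $\fu^\vee=\fh/\fh_{>-1}$. Any vector $\xi$ in this eigenspace is fixed by the $p$-group $P$. Let $\xi_r$ be its nonzero component of lowest weight. For $g\in P$, the component of $\Ad(g)\xi-\xi$ of weight $r+1$ is $[v_g,\xi_r]$. If $r\leq-2$, all these components vanish, which contradicts Lemma~\ref{kempf}. So $\xi$ lies in $\fh_{>-2}/\fh_{>-1}$. The group $U$ acts trivially on this space, which is dual to $\fh_{[1,2)}$. Hence $\dim H^2(G_K,\fu)\leq\dim V$. The Euler characteristic formula gives
\begin{equation}\label{tangent}
\dim Z^1(G_K,\fu)\leq(m+1)\dim\fu+\dim V .
\end{equation}

The continuous $U$-valued cocycles for $\rho_0$ form an affine scheme of finite type over $\F_q$. Indeed, they all factor through one finite quotient of $G_K$, because $\ker\rho_0$ is topologically finitely generated and $U$ has finite class and exponent. The cocharacter $x$ grades the coordinate ring. The root coordinates of the $c(g)$ are generators of degrees $\langle\alpha,x\rangle\geq1$, and the cocycle relations are homogeneous of degrees at most $\max_\alpha\langle\alpha,x\rangle$. The tangent space at the trivial cocycle has dimension at most $(m+2)\dim\fu$. By the graded Nakayama lemma, the scheme embeds in an affine space of bounded dimension, where it is defined by equations of bounded degree.

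By B\'ezout's theorem, the sum of the degrees of its irreducible components is then bounded independently of $q$ and $\rho_0$. The cocycles we are counting lie on components whose dimension is bounded by \eqref{tangent}. The lemma follows.
\end{proof}

We next sort the $\rho_0$ into finitely many types. Such a parameter is determined by the images $s$ and $f$ of a fixed generator of tame inertia and a fixed Frobenius lift. The semisimple element $f$ normalizes a maximal torus of $Z_L(s)^\circ$, by \cite[Theorem 7.5]{Ste}. After conjugation by $L(\overline{\F}_p)$, we may therefore assume that
\[
s\in T,\qquad f=a\dot{w},\qquad a\in(T^{\dot w})^\circ,
\]
where $\dot w$ is the Tits representative of an element of $W\rtimes\langle\theta\rangle$. The relation $\dot ws\dot w^{-1}=s^{p^m}$ leaves finitely many possibilities for $s$. As $a$ varies, the subspaces $\fh^{\rho_0}$ and $V$ take finitely many values, since they are sums of joint eigenspaces of $x$, $\dot w$ and $(T^{\dot w})^\circ$ inside eigenspaces of $s$. We call $(s,\dot w,\fh^{\rho_0},V)$ a \emph{type} of $\rho_0$.

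For a given type, let $Z\subset(T^{\dot w})^\circ$ be the subgroup which acts trivially on $V$. Put
\[
d_0=\dim\fh_0^{\rho_0},\qquad d_1=\dim\fh_{(0,1)}^{\rho_0}=\dim\fh^{\rho_0}_{(-1,0)} .
\]
The elements $a$ which give this type lie in one coset of $Z$. The centralizer of $\rho_0$ in $L$ is smooth of dimension $d_0$, because the image of $\rho_0$ has order prime to $p$. So the pairs $(s,f)$ of this type lie in a fixed variety of dimension at most $\dim L-d_0+\dim Z$. The number of $\rho_0$ over $\F_q$ of this type is thus
\begin{equation}\label{tamecount}
O(q^{\dim L-d_0+\dim Z}).
\end{equation}

\begin{lemma}\label{inequality}
We have $\dim V+\dim Z\leq d_0+2d_1$.
\end{lemma}
\begin{proof}
Take the Teichm\"uller lifts of $s$, $a$ and $\omega$, and view them over $\mathbb{C}$. Since $s$ and $a\dot w$ generate a finite group of order prime to $p$, none of the dimensions changes. The lift of the subtorus $Z^\circ$ still acts trivially on $V$. Let $v\mapsto v^*$ be the antilinear anti-involution of $\fh_{\mathbb{C}}$ given by the pinning, with its associated Hermitian inner product. It commutes with $s$ and $a\dot w$, and it exchanges $\fh_r$ and $\fh_{-r}$. For $v,v'\in V$, the bracket $[v,v'^*]$ lies in $\fh_{(-1,1)}^{\rho_0}$, which has dimension $d_0+2d_1$. It is also orthogonal to the subspace $\Lie Z^\circ$. It is therefore enough to find $v\in V$ for which $v'\mapsto[v,v'^*]$ is injective on $V$.

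We may assume $V\neq0$. Let $v$ minimize $\|[v,v^*]\|^2$ on the unit sphere of $V$, and let $\beta$ be the minimum. Then $\beta>0$, because a nonzero nilpotent element is not normal. For $v'\in V$, the function
\[
z\mapsto\|[v+zv',(v+zv')^*]\|^2-\beta\|v+zv'\|^4
\]
on $\mathbb{C}$ is nonnegative and vanishes at $0$. So its coefficient of $z\bar z$ is nonnegative, which gives
\[
2\|[v,v'^*]\|^2+2\langle[v,v^*],[v',v'^*]\rangle\geq2\beta\|v'\|^2 .
\]
By the Jacobi identity, $\langle[v,v^*],[v',v'^*]\rangle=\|[v,v'^*]\|^2-\|[v,v']\|^2$. Hence $2\|[v,v'^*]\|^2\geq\beta\|v'\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
Fix $x$ and a type. Consider the triples $(k,\rho_0,c)$, where $k\in H(\F_q)$, the parameter $\rho_0$ has the given type, and $c$ is as in Lemma~\ref{normalform}. Each triple gives a parameter $k(c\rho_0)k^{-1}$, and every parameter arises in this way for some $x$ and some type.

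Conjugation by $U_x(\F_q)^{\rho_0}\,U(\F_q)$ changes $c$ but not $\rho_0$, and preserves conditions (2) and (3). This group has order $q^{\dim\fu+d_1}$, since the image of $\rho_0$ has order prime to $p$. A further conjugation by $L(\F_q)$ preserves the three conditions and the type. So a parameter which comes from one triple comes from at least $|L(\F_q)|\,q^{\dim\fu+d_1}$ of them. By Lemma~\ref{cocycles} and \eqref{tamecount}, the number of these parameters is $O(q^{j+\dim H})$, where
\[
j=m\dim\fu+\dim V+\dim Z-d_0-d_1 .
\]
Lemma~\ref{inequality} gives $j\leq m\dim\fh_{\geq1}+\dim\fh_{(0,1)}\leq mN$.
\end{proof}

\section{Connections to Galois representations}\label{sec:galois}

In this section we transfer the classes $[C]^{\vir}$ to $\Spec R$ and identify them. We return to the notation of Sections~\ref{sec:models} and \ref{sec:wach}, assume $p\nmid|W|$, and set $d=N+\dim H$.

Let $S$ be a finite local $\La$-algebra in which $p$ is nilpotent. Fontaine's theory \cite{Fon}, for the cyclotomic $\Z_p$-extension, gives an exact tensor equivalence between finite free $S$-representations of $G_{\Qp}$ and finite projective \'etale $(\phz,\Gamma)$-modules over $S(\!(u)\!)$. By the Tannakian formalism, an $L$-parameter $\rho$ over $S$ gives an $\LG$-torsor over $S(\!(u)\!)$ with actions of $\phz$ and $\Gamma$. The embedding $K_G\hookrightarrow F$ trivializes the induced $\langle\theta\rangle$-torsor. In this trivialization $\phz$ acts by $\theta^{-1}$, since on the module of an unramified representation $\phz$ acts by the inverse of arithmetic Frobenius.

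We obtain an equivalence $\rho\mapsto D(\rho)$ between $L$-parameters over $S$, up to conjugation by $H(S)$, and $H$-torsors $D$ over $S(\!(u)\!)$ with an isomorphism $\phz^*D\cong D$ and a commuting continuous action of $\Gamma$. If $\cN$ is a Wach module over $S$, the condition $B\in\cK(u)$ implies that $\gamma$ acts with $p$-power order modulo each power of $u$. So $\cN[1/u]$ is such a torsor. We call $\cN$ a \emph{Wach lattice} in it. Passing to the limit gives the same notions over the ring of integers $\La'$ of a finite extension of $F$.

\begin{prop}\label{berger}
An $L$-parameter $\rho$ over $\La'$ is crystalline if and only if $D(\rho)$ contains a Wach lattice with one leg, of some height. This lattice is unique. The Hodge type of $\rho$, suitably normalized, is the $\mu$ for which $x_1=x_2\in\Fl_\mu$. The lattice has height $\leq h$ if $E_1^\mu\in LH^{\leq h}$.
\end{prop}
\begin{proof}
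We use the following results of Berger \cite[\S\S II.1, III.4]{Ber}. A $\Z_p$-representation is crystalline if and only if its $(\phz,\Z_p^\times)$-module contains a free $\Z_p[\![\pi]\!]$-lattice with two properties: it is stable under $\Z_p^\times$, which acts trivially modulo $\pi$; and its Frobenius is an isomorphism after inverting $\phz(\pi)/\pi$. This lattice is unique and compatible with tensor products, and it is exact in the representation after inverting $p$. The elementary divisors of its Frobenius are given by the Hodge--Tate weights. Since $\mu_{p-1}$ acts trivially modulo $\pi$, taking invariants descends the lattice to $\Z_p[\![u]\!]$.

Applied to a faithful representation of $\LG$, these results give the ``if'' direction and uniqueness. Conversely, suppose that $\rho$ is crystalline. Berger's lattices define a tensor functor from representations of $\LG$ to free $\La'[\![u]\!]$-modules. It is exact after inverting $p$, and also at the prime $(\varpi')$, where its completion is $D(\rho)$. So it defines an $\LG$-torsor on the punctured spectrum of $\La'[\![u]\!]$, which reduces to $H$ as above. Torsors under a reductive group extend uniquely across the closed point of a regular local ring of dimension two \cite[Theorem 6.13]{CTS}. The extension is the required lattice.

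The statement about Hodge types follows by applying the description of the Hodge--Tate weights over $K_G$ to all representations of $H$. The bound on the height can be checked at the prime $(E_1)$.
\end{proof}

We now construct the analogue of Kisin's resolution; for $\GL_n$ and one leg, compare \cite{BV}. Identities of cycles may be checked after enlarging $F$. Since $H$-torsors over the maximal unramified extension of $\F(\!(u)\!)$ are trivial, we may assume that $D(\rhobar)$ is a trivial torsor. Let $\fm$ be the maximal ideal of $R$, and let $D_i$ be the torsor attached to the universal lift modulo $\fm^i$. As $H$ is smooth, the $D_i$ can be trivialized compatibly.

\begin{prop}\label{resolution}
There is a projective morphism $\Theta:Y_{\rhobar}\to\Spec R$ whose reduction modulo $\fm^i$ classifies the Wach lattices of height $\leq h$ in $D_i$. There is a universal Wach module over $Y_{\rhobar}$. Its truncation
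\[
\Psi:Y_{\rhobar}\to Y
\]
is formally smooth of relative dimension $\dim H$ at every closed point.
\end{prop}
\begin{proof}
Let $A_i$ be the Frobenius of $D_i$. Over an $R/\fm^i$-algebra $S$, the Wach lattices form a closed subfunctor of the affine Grassmannian. If $kL^+H$ is one of them, then $\phz(k)=A_i^{-1}kA$ with $A\in LH^{\leq h}$. So the order of the pole of $\phz(k)$ exceeds that of $k$ by at most a constant. On the other hand, it is at least $p$ times that of $k$, up to a constant. This is because $\phz$ is faithfully flat on $S[\![u]\!]$ and $\phz(u^{p^j})=u^{p^{j+1}}$ for large $j$. Hence the poles of $k$, and likewise those of $k^{-1}$, are bounded independently of $S$. The functor is thus a projective $R/\fm^i$-scheme, and the determinant line bundle is ample on it, compatibly in $i$.

Grothendieck's existence theorem gives $Y_{\rhobar}$. Applied modulo each power of $uQ$, it also gives the universal Wach module. The completed local ring of $Y_{\rhobar}$ at a closed point classifies deformations of a Wach module, together with a lift of the given trivialization of the associated Galois torsor. The last assertion now follows from Proposition~\ref{straighten}.
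\end{proof}

All the schemes involved are excellent, and every point of $Y_{\rhobar}$ specializes to a closed point. So $\Psi$ is a regular morphism, and it raises the dimension of cycles by $\dim H$. In particular there is a flat pullback $\Psi^*$ on Chow groups, defined as usual through finite-dimensional approximations to the classifying space of $H_J$. It commutes with proper pushforward and with intersection with $\varpi=0$.

Let $\cX\subset\Spec R$ be the image of $\Theta$. For a gauge-stable cycle $C$ on $\cM$ or $\cM_\F$, define
\[
\tr(C)=\Theta_*\Psi^*[C]^{\vir}.
\]
Then $\tr(M(\lambda,\nu))$ lies in $A_{d+1}(\cX)$, and its intersection with $\varpi=0$ is the class $\tr(M(\lambda,\nu)_\F)\in A_d(\cX_\F)$.

We need one more construction. For $j\geq0$, let $\cP_j\to Y_{\rhobar}$ be the projective scheme of those modifications $\cN'$ of the universal Wach module $\cN$ along $E_1$ which satisfy two conditions. First, $\cN'$ is given locally by an element $k$ with $k,k^{-1}\in E_1^{-j}M_n(\fA_S)$. Second, with the induced $\phz$ and $\gamma$, it is again a Wach module of height $\leq h$. This makes sense because $\phz(k)$ has poles only along $E_2$. Modulo $\fm^i$, the module $\cN'$ is another Wach lattice in $D_i$. By Grothendieck's existence theorem, $(\cN,\cN')$ therefore defines a closed immersion
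\begin{equation}\label{pairs}
\cP_j\hookrightarrow Y_{\rhobar}\times_RY_{\rhobar},
\end{equation}
whose image is stable under the exchange of the two factors.

\subsection{Special fiber: the dimension bound}

\begin{prop}\label{dimension}
We have $\dim\cX_\F\leq d$.
\end{prop}
\begin{proof}
Over an $\F$-algebra, the pole estimate in the proof of Proposition~\ref{resolution} bounds the relative position of any two Wach lattices of height $\leq h$ in terms of $h$ alone. Since $E_1=u$ over $\F$, the map \eqref{pairs} is an isomorphism modulo $\varpi$ for large $j$. By Proposition~\ref{straighten}, $(\cP_j)_\F$ is the pullback under $\Psi$ of a projective morphism $\cP\to Y_\F$. The fiber of $\cP$ at $\cN$ is the scheme of all Wach lattices of height $\leq h$ in $\cN[1/u]$. Let $Y_r\subset Y_\F$ be the locally closed substack where this fiber has dimension $r$.

An $\F_q$-point of $Y_r$ gives an $L$-parameter over $\F_q$. The Wach lattices for that parameter are the $\F_q$-points of one fiber of $\cP$, so there are $O(q^r)$ of them, uniformly. By Theorem~\ref{count}, the number of $\F_q$-points of $Y_r$, each weighted by the inverse of the order of its automorphism group, is $O(q^{N+r})$. Lang's theorem for $H_J$ and the Lang--Weil estimate give $\dim Y_r\leq N+r$.

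Let $\cX'$ be an irreducible component of $\cX_\F$, and let $r$ be the dimension of the fiber of $\Theta$ over its generic point. Let $y$ be the generic point of an $r$-dimensional component of that fiber. The closure of $y$ has dimension $\dim\cX'+r$. By \eqref{pairs}, the point $\Psi(y)$ lies in $Y_r$. So the closure of $y$ has dimension at most $N+r+\dim H$.
\end{proof}

It follows that $\dim\cX\leq d+1$. Hence $A_{d+1}(\cX)$ and $A_d(\cX_\F)$ are groups of cycles, with no rational equivalences. Moreover, an element of $A_{d+1}(\cX)$ is determined by its restriction to $\cX[1/p]$.

\subsection{Generic fiber: moving the second leg}

\begin{prop}\label{trace}
If $a_\lambda m_{\theta\nu}=\sum_\mu n'_\mu a_\mu$, then
\[
\tr(M(\lambda,\nu))=\sum_\mu n'_\mu[\Spec R^\mu].
\]
\end{prop}
\begin{proof}
We may work after inverting $p$. Consider the regular morphism $\kappa\Psi:Y_{\rhobar}[1/p]\to[\cC/H]$. By our convention on $h$, the diagonal embeds $\Fl'$ in $\cC$. Let $Y'$ be the preimage of $\cC'$. Let $Y^\Delta=\coprod_\mu Y^\mu$ be the preimage of the diagonal copy of $\Fl'=\coprod_\mu\Fl_\mu$.

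By Remark~\ref{meaning}, a point of $\cP_{2h}[1/p]$ is a point of $Y_{\rhobar}[1/p]$, with invariants $(x_1,x_2)$, together with a new first invariant $x_1'$ subject to the bounds. Consider the closed subscheme on which $(x_1,x_2)\in\cC'$ and $x_1'=x_2$. The bounds are automatic there, since $x_1$ and $x_2$ both lie in $\Gr_1^{\leq h}$. The first projection in \eqref{pairs} identifies this subscheme with $Y'$. The second projection identifies it with the scheme of points of $Y^\Delta$ together with an $x_1$ such that $(x_1,x_2)\in\cC'$. We obtain a Cartesian square
\[
\xymatrix{Y'\ar[r]\ar[d]&[\cC'/H]\ar[d]^{x_2}\\ Y^\Delta\ar[r]&[\Fl'/H]}
\]
whose horizontal arrows are flat and whose left arrow is a morphism of $R$-schemes. By Proposition~\ref{genericclass} and flat base change, the restriction of $\tr(M(\lambda,\nu))$ to $\cX[1/p]$ is $\sum_\mu n'_\mu\Theta_*[Y^\mu]$.

The scheme $Y^\mu$ is regular, since it has a regular morphism to $[\Fl_\mu/H]$. By properness, its points over a finite extension of $F$ extend to the ring of integers. They are therefore the lifts of $\rhobar$ equipped with a Wach lattice with one leg, of type $\mu$. By Proposition~\ref{berger}, the proper map $Y^\mu\to\Spec R[1/p]$ is injective on $\overline{\Q}_p$-points, with image $\Spec R^\mu[1/p]$. These schemes are reduced and Jacobson of characteristic $0$, so the map is finite and birational onto its image. Thus $\Theta_*[Y^\mu]=[\Spec R^\mu[1/p]]$.
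\end{proof}

\subsection{The Breuil--M\'ezard identities}

Define a homomorphism $\mathcal{Z}$ from $\Z[X]^{\sgn}$ to the group of $d$-dimensional cycles on $\Spec R/\varpi$ by
\[
\mathcal{Z}(a_\mu)=[\Spec R^\mu/\varpi].
\]
The next theorem needs no hypothesis on $G^{\mathrm{der}}$.

\begin{thm}\label{relation}
For all strictly dominant $\lambda$ and all dominant $\nu$,
\[
\mathcal{Z}(a_\lambda m_{p\nu})=\mathcal{Z}(a_\lambda m_{\theta\nu}).
\]
\end{thm}
\begin{proof}
Intersecting Proposition~\ref{trace} with $\varpi=0$ gives $\tr(M(\lambda,\nu)_\F)=\mathcal{Z}(a_\lambda m_{\theta\nu})$. In particular, $\tr(M(\mu,0)_\F)=\mathcal{Z}(a_\mu)$. Applying $\tr$ to Theorem~\ref{modelidentity} now gives the stated equality in $A_d(\cX_\F)$. By Proposition~\ref{dimension}, it is an equality of cycles.
\end{proof}

It remains to recall why these are all the relations. Let $I\subset\Z[X]^W$ be the ideal generated by the elements $m_{p\nu}-m_{\theta\nu}$. Let $K_0(G(\F_p))$ be the Grothendieck group of $\overline{\F}_p$-representations of $G(\F_p)$.

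\begin{lemma}\label{steinberg}
If $G^{\mathrm{der}}$ is simply connected, restriction to $G(\F_p)$ induces an isomorphism $\Z[X]^W/I\cong K_0(G(\F_p))$. This group is spanned by the $V_\lambda$ with $\lambda$ $p$-restricted.
\end{lemma}
\begin{proof}
Raising the matrix entries of an algebraic representation to the $p$th power multiplies its weights by $p$. Conjugating it by the Frobenius of $\overline{\F}_p$ applies $\theta$ to its weights. The two resulting representations agree on $G(\F_p)$, so restriction kills $I$.

Let $L(\lambda)$ be the simple module of highest weight $\lambda$. Write $\lambda=\lambda'+p\lambda''$, with $\lambda'$ $p$-restricted and $\lambda''$ dominant. Steinberg's tensor product theorem gives
\[
\ch L(\lambda)\equiv\ch L(\lambda')\cdot\ch L(\theta\lambda'')\pmod I.
\]
If $\lambda$ is not $p$-restricted, every weight on the right has smaller height $\sum_{\alpha>0}\langle\alpha,-\rangle$ than $\lambda$. By induction, $\Z[X]^W/I$ is spanned by the $\ch L(\lambda)$ with $\lambda$ $p$-restricted. These classes depend only on $\lambda$ modulo $(p-\theta)X^W$. The $p$-restricted weights modulo $(p-\theta)X^W$ parametrize the irreducible representations of $G(\F_p)$; see \cite[Appendix]{Her} and \cite[\S 9.2]{GHS}. So this spanning set maps bijectively to a basis, which proves the first statement. The same induction on the height proves the second.
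\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By the Weyl character formula, $a_\eta\ch V_\lambda=a_{\lambda+\eta}$. By Theorem~\ref{relation}, the homomorphism $\chi\mapsto\mathcal{Z}(a_\eta\chi)$ on $\Z[X]^W$ kills $I$. By Lemma~\ref{steinberg}, it factors uniquely through $K_0(G(\F_p))$. We let $Z_\sigma$ be the image of the class of $\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lifts}]
The cycle attached to $V_{\lambda_0}$ is nonzero. So (1) follows from the last statement of Lemma~\ref{steinberg}.

For (2), let $e(\lambda)\geq0$ be the Hilbert--Samuel multiplicity of $R^{\lambda+\eta}/\varpi$. By Theorem~\ref{main}, it is a fixed complex linear combination of the values of the Brauer character of $V_\lambda$. Each semisimple element of $G(\F_p)$ is conjugate over $\overline{\F}_p$ to an element $t$ of the maximal torus. By the Weyl character formula, the value at $t$ is $\sum_{t'\in Wt}P_{t'}(\lambda)\lambda(t')$, where we lift roots of unity to $\mathbb{C}$. Here $P_{t'}$ is a constant times the product of the $\langle\alpha,\lambda+\eta\rangle$ over the positive $\alpha$ with $\alpha^\vee(t')=1$. If $t$ is not central, this value is $o(\dim V_\lambda)$ as $\lambda$ moves away from the walls.

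Let $X'\subset X$ be the group of weights which are trivial on the $\F_p$-points of the center. The character $\lambda\mapsto\lambda(t')$ is trivial on $X'$ exactly when $t$ is central. On $\lambda_0+X'$ we can therefore write
\[
e(\lambda)=c\cdot\dim V_\lambda+\sum_{\psi\neq1}P_\psi(\lambda)\,\psi(\lambda-\lambda_0),
\]
where $\psi$ runs over finitely many finite order characters of $X'$, the $P_\psi$ are polynomials, and the sum is $o(\dim V_\lambda)$. In particular $c\geq0$.

On each coset of a suitable subgroup of finite index in $X'$, the function $e$ is given by a polynomial. The average of these polynomials is $c\cdot\dim V_\lambda$. They are not all zero, since $e(\lambda_0)>0$. Consider their homogeneous parts of the largest degree that occurs. These are nonnegative on the dominant cone, so they cannot sum to zero. Hence $c>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar} R.~Bartlett, \emph{Cycles relations in the affine grassmannian and applications to Breuil--M\'ezard for $G$-crystalline representations}, arXiv:2305.06455.

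\bibitem{BLL} R.~Bartlett, B.~V.~Le Hung and B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A.~Dotto, arXiv:2604.17466.

\bibitem{BMRT} M.~Bate, B.~Martin, G.~R\"ohrle and R.~Tange, \emph{Complete reducibility and separability}, Trans. Amer. Math. Soc. \textbf{362} (2010).

\bibitem{BG} R.~Bellovin and T.~Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory \textbf{13} (2019).

\bibitem{BV} R.~Bellovin and O.~Venjakob, \emph{Wach modules, regulator maps, and epsilon-isomorphisms in families}, arXiv:1610.09920.

\bibitem{Ber} L.~Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. \textbf{140} (2004).

\bibitem{BFM} R.~Bezrukavnikov, M.~Finkelberg and I.~Mirkovi\'c, \emph{Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices}, Compos. Math. \textbf{141} (2005).

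\bibitem{BGK} B.~Bhatt, T.~Gee and M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.

\bibitem{BM} C.~Breuil and A.~M\'ezard, \emph{Multiplicit\'es modulaires et repr\'esentations de $\GL_2(\Z_p)$ et de $\Gal(\overline{\Q}_p/\Qp)$ en $\ell=p$}, Duke Math. J. \textbf{115} (2002).

\bibitem{CEGS} A.~Caraiani, M.~Emerton, T.~Gee and D.~Savitt, \emph{The geometric Breuil--M\'ezard conjecture for two-dimensional potentially Barsotti--Tate Galois representations}, arXiv:2207.05235.

\bibitem{CL} A.~Caraiani and B.~Levin, \emph{Kisin modules with descent data and parahoric local models}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem{CTS} J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. \textbf{244} (1979).

\bibitem{EdG1} D.~Edidin and W.~Graham, \emph{Equivariant intersection theory}, Invent. Math. \textbf{131} (1998).

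\bibitem{EdG2} D.~Edidin and W.~Graham, \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. \textbf{120} (1998).

\bibitem{EG14} M.~Emerton and T.~Gee, \emph{A geometric perspective on the Breuil--M\'ezard conjecture}, J. Inst. Math. Jussieu \textbf{13} (2014).

\bibitem{EG23} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. \textbf{215}, 2023.

\bibitem{FLH} T.~Feng and B.~V.~Le Hung, \emph{Mirror symmetry and the Breuil--M\'ezard conjecture}, arXiv:2310.07006.

\bibitem{Fon} J.-M.~Fontaine, \emph{Repr\'esentations $p$-adiques des corps locaux I}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem{Ful} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{GHS} T.~Gee, F.~Herzig and D.~Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. \textbf{20} (2018).

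\bibitem{GK} T.~Gee and M.~Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi \textbf{2} (2014).

\bibitem{Her} F.~Herzig, \emph{The weight in a Serre-type conjecture for tame $n$-dimensional Galois representations}, Duke Math. J. \textbf{149} (2009).

\bibitem{Kempf} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).

\bibitem{Kir} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem{KisinPSS} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem{MFFGS} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. \textbf{170} (2009).

\bibitem{KisinFM} M.~Kisin, \emph{The Fontaine--Mazur conjecture for $\GL_2$}, J. Amer. Math. Soc. \textbf{22} (2009).

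\bibitem{Laf} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem{LLHLM} D.~Le, B.~V.~Le Hung, B.~Levin and S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. \textbf{231} (2023).

\bibitem{Lee} H.~Lee, \emph{Emerton--Gee stacks, Serre weights, and Breuil--M\'ezard conjectures for $\mathrm{GSp}_4$}, arXiv:2304.13879.

\bibitem{Lev} B.~Levin, \emph{Local models for Weil-restricted groups}, Compos. Math. \textbf{152} (2016).

\bibitem{Lin} Z.~Lin, \emph{The topological Breuil--M\'ezard conjecture for classical groups}, arXiv:2508.19722.

\bibitem{Ness} L.~Ness, \emph{A stratification of the null cone via the moment map}, Amer. J. Math. \textbf{106} (1984).

\bibitem{PR} G.~Pappas and M.~Rapoport, \emph{$\Phi$-modules and coefficient spaces}, Mosc. Math. J. \textbf{9} (2009).

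\bibitem{Pas} V.~Pa\v{s}k\=unas, \emph{On the Breuil--M\'ezard conjecture}, Duke Math. J. \textbf{164} (2015).

\bibitem{PY} D.~Pham and S.~Yin, \emph{On some new cases of the Breuil--M\'ezard conjecture for $\check{G}$-crystalline representations}, arXiv:2612.15926.

\bibitem{stacks} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\bibitem{Ste} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

\end{thebibliography}

\end{document}
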